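\documentclass[12pt]{article}

\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{times}
\numberwithin{equation}{section}

\newcommand{\R}{{\bf R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\dv}{\mathop{\rm div}}
\newcommand{\curl}{\mathop{\rm curl}}
\newcommand{\eop}{\hfill$\Box$\medskip}

\title{Stability of planar flows with vortex filaments in ${\bf R}^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract.} We study global in time regular solutions of the
Navier-Stokes equations in $\R^3$ which start near a two dimensional flow.
The flow may be generated by any finite measure of vorticity together with
any velocity of finite planar energy. We prove that it is stable under
perturbations small in $BMO^{-1}(\R^3)$ and, simultaneously, under
deformations of its initial vortex lines by maps close to the identity in the
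Lipschitz seminorm. The admissible size of both depends only on the norm of
the planar datum. In particular, a vortex filament of arbitrary circulation
placed on a Lipschitz graph of small slope generates a global smooth solution.

\section{Introduction}

One way to construct large regular solutions of the Navier-Stokes equations
is to take a flow which is known to be global and to prove its stability. For
flows decaying in all three directions this is well understood \cite{GIP},
even in the Koch-Tataru space $BMO^{-1}$ \cite{ADT}. A two dimensional flow,
regarded as a flow in $\R^3$, does not decay along one axis and needs a
separate treatment.

Stability of planar flows of finite energy was proved in \cite{PRST} for
perturbations small in $H^1(\R^3)$; see \cite{If}, \cite{BLNNT} for periodic
settings. Mucha \cite{Mu} considered smooth flows $w$ such that
\begin{equation}\label{mucha}
\int_0^\infty\!\!\int_{\R^2}\sup_z|\nabla w(t,x,z)|^2\,dx\,dt<\infty
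\end{equation}
and perturbations $u_0\in H^1\cap W^{3/2}_4$. He required that either
$\|u_0\|_{L_2}$ or $\|\partial_zu_0\|_{L_2}$ be small, depending on $w$ and on
the full norm of $u_0$. In the second case he also required smallness of
$\partial_zw$. Data varying slowly in one direction form a neighbouring
subject \cite{CG}, \cite{LZ}, which we do not pursue.

Condition (\ref{mucha}) excludes planar flows with nonzero total circulation,
and also point vortices at the initial time. In the plane such flows are well
understood: every finite measure of vorticity generates a unique global
solution \cite{GMO}, \cite{GW}, \cite{GG}. In $\R^3$ these data describe
parallel vortex filaments and sheets. Filaments of small circulation were
treated in \cite{GM}. For large circulation the closest result is due to
Bedrossian, Germain and Harrop-Griffiths \cite{BGH}. They proved global
stability of a single straight filament under perturbations whose vorticity is
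small in the $L_1(\R^2)$-valued Wiener algebra in $z$ and satisfies an
additional weighted bound. They also solved the problem locally in time for
smooth closed filaments. To our knowledge, global solutions from a curved
filament of large circulation have been obtained only under a symmetry
assumption, for circles \cite{FS}, \cite{GS} and for helices \cite{GH}.

We shall prove that all these planar flows are stable in $BMO^{-1}(\R^3)$, and
that their vortex lines may also be bent.

\smallskip

We normalize the viscosity to one and consider
\begin{equation}\label{ns}
\begin{array}{ll}
\partial_tv+v\cdot\nabla v-\Delta v+\nabla p=0,\qquad \dv v=0
&\quad\mbox{in }\R^3\times(0,\infty),\\
v|_{t=0}=v_0&\quad\mbox{on }\R^3.
\end{array}
\end{equation}
By a solution we mean a solution of the integral equation
\begin{equation}\label{mild}
v=e^{t\Delta}v_0-B(v,v),\qquad
B(f,g)(t)=\int_0^te^{(t-s)\Delta}\PP\dv(f\otimes g)(s)\,ds,
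\end{equation}
where $\PP$ is the Leray projection and
$(\dv(f\otimes g))_j=\partial_i(f_ig_j)$. We write $\bar x=(x,z)\in\R^2\times\R$
and $v=(v^h,v^z)$. A field is called {\it planar} if it does not depend on
$z$; it may have three components. The planar Biot-Savart kernel and the Oseen
vortex are
$$
K(x)=\frac{(-x_2,x_1,0)}{2\pi|x|^2},\qquad
W(t,x)=e^{t\Delta}K=\big(1-e^{-|x|^2/4t}\big)K(x).
$$
For every $\alpha\in\R$ the field $\alpha W$ solves (\ref{ns}), because
$W\cdot\nabla W$ is a gradient.

We use the notation
$$
\|f\|_p=\big\|\sup_z|f(\cdot,z)|\,\big\|_{L_p(\R^2)},
$$
so for a planar field $\|f\|_p$ is the $L_p(\R^2)$-norm. For fields depending
on time we put
$$
N_T(f)=\sup_{0<t\le T}t^{1/2}\|f(t)\|_\infty,\qquad
[f]_T=N_T(f)+\sup_{0<t\le T}t^{1/4}\|f(t)\|_4,
$$
and we omit $T$ when $T=\infty$. The Koch-Tataru space $X$ is defined by the
norm
$$
\|f\|_X=N(f)+\sup_{\bar x,R}\Big(R^{-3}\int_0^{R^2}\!\!
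\int_{|\bar y-\bar x|<R}|f|^2\,d\bar y\,dt\Big)^{1/2}.
$$
The norm of $u_0$ in $BMO^{-1}$ is the second of these terms for
$f=e^{t\Delta}u_0$. Our reference flows are the following.

\smallskip

{\it {\bf Definition.} Let $M>0$. We write $w\in\Xi_M$ if $w$ is a planar
solution of (\ref{mild}) with $[w]<\infty$ and with initial datum
\begin{equation}\label{data}
w_0=K*\mu+a,\qquad \|\mu\|+\|a\|_2\le M.
\end{equation}
Here $\mu$ is a finite signed measure on $\R^2$ with total variation
$\|\mu\|$, and $a\in L_2(\R^2;\R^3)$ is divergence free.}

\smallskip

For $\mu=0$ we get the planar flows of finite energy, and for $a=0$ the flows
of \cite{GMO}, \cite{GG}.

Next we describe the deformations. Let $\Phi:\R^3\to\R^3$ be Lipschitz with
$\|\nabla\Phi-I\|_{L_\infty}\le1/2$, so that $\Phi$ is a bi-Lipschitz
homeomorphism. We put
\begin{equation}\label{push}
\Phi_\#w_0=\PP\Big[\big((\nabla\Phi)^{-T}w_0\big)\circ\Phi^{-1}\Big].
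\end{equation}
The field in brackets is the image of the one-form $w_0\cdot d\bar x$. Thus
$\Phi_\#w_0$ is the velocity obtained when $\Phi$ moves the vortex lines of
$w_0$ and keeps their circulations. The integral of the power $3/2$ of this
field over any ball of radius $R$ is at most $CR^{3/2}$. The operator $\PP$ is
bounded on this Morrey space \cite{CF}, so (\ref{push}) is well defined. For
$\Phi={\rm id}$ it gives $w_0$.

Our main theorem reads as follows.

\smallskip

{\it {\bf Theorem 1.} Let $M>0$. Every datum (\ref{data}) generates exactly
one $w\in\Xi_M$. Moreover, there are positive numbers $\varepsilon$, $r$,
$C_M$, depending only on $M$, with the following property. Let $w\in\Xi_M$,
let $u_0\in BMO^{-1}(\R^3)$ be divergence free, and assume that
\begin{equation}\label{small}
\delta:=\|\nabla\Phi-I\|_{L_\infty}+\|u_0\|_{BMO^{-1}}\le\varepsilon.
\end{equation}
Then:

\smallskip

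(i) problem (\ref{ns}) with $v_0=\Phi_\#w_0+u_0$ has a global solution $v$,
smooth for $t>0$, such that
\begin{equation}\label{main}
\|v\circ\Phi-w\|_X\le C_M\delta\le r,
\end{equation}
and it is the only solution with $\|v\circ\Phi-w\|_X\le r$;

\smallskip

(ii) if $\Phi={\rm id}$ and $u_0$ lies in the closure of the Schwartz class in
$BMO^{-1}$, then
\begin{equation}\label{asym}
\lim_{t\to\infty}t^{1/2}\|v(t)-\alpha W(t)\|_{L_\infty(\R^3)}=0,
\qquad\mbox{where }\alpha=\mu(\R^2).
\end{equation}}

Let us compare this with the earlier results. The heat flow does not increase
$\sup_z\|u_0(\cdot,z)\|_{L_2(\R^2)}$, and therefore
$$
\|u_0\|_{BMO^{-1}}\le C\sup_z\|u_0(\cdot,z)\|_{L_2(\R^2)}
\le C\|u_0\|_{L_2(\R^3)}^{1/2}\|\partial_zu_0\|_{L_2(\R^3)}^{1/2}.
$$
So for $w\in\Xi_M$ the two alternatives of \cite{Mu} merge into smallness of
one scale invariant product. No other norm of $u_0$ enters, and (\ref{mucha})
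is not needed. The forced and the non-planar flows admitted in \cite{Mu} are
dealt with in Theorem 2 below.

The space $BMO^{-1}$ contains the velocity of every vorticity measure whose
mass in balls of radius $R$ is $O(R)$, see \cite{KT}. Hence the case
$w_0=\alpha K$, $\Phi={\rm id}$ covers the data of the global theorem of
\cite{BGH}. It also covers singular perturbations, for instance a weak filament
crossing the strong one. Taking $\mu=\sum_j\alpha_j\delta_{x_j}$ we obtain
stability of any system of parallel filaments. The threshold depends on
$\sum_j|\alpha_j|$ only, and not on the number of filaments or the distances
between them. Already for $w=0$ one cannot replace $BMO^{-1}$ by
$\dot B^{-1}_{\infty,\infty}$ \cite{BP}.

The deformation $\Phi$ cannot be absorbed into $u_0$, because two different
filaments of circulation $\alpha$ are at distance at least $c|\alpha|$ in
$BMO^{-1}$. For $w_0=\alpha K$ and $\Phi(x,z)=(x+\gamma(z),z)$ one computes
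$$
\curl\Phi_\#w_0=\alpha\,(\gamma'(z),1)\,\delta_0(x-\gamma(z)).
$$
So {\it for every $\alpha$, the filament of circulation $\alpha$ on the graph of
any Lipschitz function $\gamma:\R\to\R^2$ with
$\|\gamma'\|_{L_\infty}\le\varepsilon(|\alpha|)$ generates a global smooth
solution.} No symmetry, decay or further smoothness of the curve is assumed. If
$\gamma(z)=(\varepsilon|z|,0)$, uniqueness shows that the solution is
self-similar; it starts from a filament with a corner.

For $u_0=0$, statement (ii) says that the Oseen vortex attracts all flows of
the class $\Xi_M$. This is known for $a=0$ \cite{GW}. For general $a\in L_2$
we know it only for small circulation, from the work on exterior domains in
\cite{IKL}; see also \cite{GMa}.

The number $\varepsilon$ comes from a compactness argument and is not explicit.
We claim uniqueness only in the ball stated in (i).

The proof consists in inverting the linearized operator on $X$. This operator
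gains horizontal decay, so it is enough to estimate it in the norm $N$. The
class $\Xi_M$ is compact and invariant under scaling, which reduces the estimate
to a uniqueness theorem. We prove the latter by magnifying the flow at $t=0$.
In the limit the flow becomes an Oseen vortex and the perturbation becomes
planar, and two theorems of Gallay and Wayne \cite{GW} apply. Deriving an
estimate from a Liouville theorem by rescaling is a classical device, see
\cite{Si}. The fact that a fixed vertical frequency becomes negligible as
$t\to0$ was used in \cite{BGH}, and a compactness argument at $t=0$ for the
Oseen vortex in $\R^3$ appears in \cite{BG}. These papers use weighted spaces
of vorticities, while we work with bounded velocities.

From Koch and Tataru \cite{KT} we take the estimates
\begin{equation}\label{KT}
\|e^{t\Delta}u_0\|_X\le C\|u_0\|_{BMO^{-1}},\qquad
\|B(f,g)\|_X\le C\|f\|_X\|g\|_X.
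\end{equation}
We also use that bounded solutions of (\ref{mild}) are smooth
\cite[Section 4]{KNSS}. More precisely, $N(v)<\infty$ implies
$\|\nabla^kv(t)\|_\infty\le C_kt^{-(k+1)/2}$ for all $k$. The letter $C$ stands
for constants which may change from line to line.

Section 2 shows how far the energy method goes. Section 3 gives uniform bounds
for the planar flows, and Section 4 the estimate for the linearized system.
Theorem 1 is proved in Section 5.

\section{Motivation}

We begin with the flows satisfying (\ref{mucha}), where an elementary argument
is available. Let $w$ be a smooth solution of the Navier-Stokes equations with
an arbitrary external force. Then $v=w+u$ is a solution with the same force if
\begin{equation}\label{per}
\partial_tu+(w+u)\cdot\nabla u-\Delta u+\nabla p=-u\cdot\nabla w,\qquad
\dv u=0,\qquad u|_{t=0}=u_0.
\end{equation}
In this section $L_p$ means $L_p(\R^3)$, and
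$L_{p,q}=L_p(\R^2_x;L_q(\R_z))$.

\smallskip

{\it {\bf Theorem 2.} Let $w$ and $\nabla w$ be bounded on finite time
intervals, and let $D=\int_0^\infty\|\nabla w\|_2^2\,dt$ be finite. There are
absolute constants $c_0,C_0>0$ such that for every divergence free
$u_0\in H^1(\R^3)$ with
$$
\|u_0\|_{L_3}\le c_0e^{-C_0D}
$$
system (\ref{per}) has a unique global solution
$u\in C([0,\infty);H^1)\cap L_{2,loc}([0,\infty);H^2)$. It satisfies
$\|u(t)\|_{L_3}\le e^{C_0D}\|u_0\|_{L_3}$.}

\smallskip

{\bf Proof.} There is a unique local solution in this class, and it continues
as long as its $H^1$-norm stays bounded. Write $p=p_1+p_2$, where
$-\Delta p_1=\partial_i\partial_j(u_iu_j)$ and
$-\Delta p_2=2\dv(u\cdot\nabla w)$. Put $Y=\int|u||\nabla u|^2d\bar x$ and
$h=|u|^{3/2}$. Then $\|u\|_{L_9}^3\le C\|\nabla h\|_{L_2}^2\le CY$. Testing
(\ref{per}) with $|u|u$ gives
$$
\frac13\frac d{dt}\|u\|_{L_3}^3+Y\le C\int|p_1||u||\nabla u|\,d\bar x
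+\int\big(|u\cdot\nabla w|+|\nabla p_2|\big)|u|^2d\bar x.
$$
Since $\|p_1\|_{L_{9/4}}\le C\|u\|_{L_3}\|u\|_{L_9}$, the first integral is at
most
$$
\|p_1\|_{L_{9/4}}\|u\|_{L_9}^{1/2}Y^{1/2}\le C\|u\|_{L_3}Y.
$$
The Riesz transforms are bounded on $L_{3/2,3}$ \cite{Li}. Hence the second
integral is at most
$$
C\|u\cdot\nabla w\|_{L_{3/2,3}}\|u\|_{L_{6,3}}^2
\le C\|\nabla w\|_2\|h\|_{L_{4,2}}^2
\le C\|\nabla w\|_2\|u\|_{L_3}^{3/2}Y^{1/2}.
$$
In the last step we applied the planar Ladyzhenskaya inequality to the function
$x\mapsto\|h(x,\cdot)\|_{L_2(\R)}$, following the idea of \cite{Mu}.
Consequently
$$
\frac d{dt}\|u\|_{L_3}^3+\big(2-C\|u\|_{L_3}\big)Y
\le C\|\nabla w\|_2^2\|u\|_{L_3}^3.
$$
Gronwall's lemma and a continuity argument give the bound in $L_3$ and show
that $\|u\|_{L_9}^3$ is integrable in time. Finally, testing with $u-\Delta u$
yields
$$
\frac d{dt}\|u\|_{H^1}^2\le
C\big(1+\|u\|_{L_9}^3+\|w\|_{W^1_\infty}^2\big)\|u\|_{H^1}^2,
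$$
so the solution is global. \eop

{\bf Remark.} We have
$\|u_0\|_{L_3}\le C\|u_0\|_{L_2}^{1/2}\|\partial_zu_0\|_{L_2}^{1/6}
\|\nabla u_0\|_{L_2}^{1/3}$. Thus Theorem 2 gives global regularity in both
cases of \cite[Theorem 1]{Mu}, with no condition on $\partial_zw$. For the Oseen
vortex, however, $\|\nabla(\alpha W)\|_2^2=\alpha^2/(8\pi t)$. The same
computation then loses a factor $(t/s)^{C\alpha^2}$ between times $s$ and $t$,
and it fails both as $s\to0$ and as $t\to\infty$. The rest of the paper removes
this loss.

\section{Control of the planar flow}

Here we construct the flows of the class $\Xi_M$ and bound them in terms of $M$.
The operators $e^{t\Delta}\PP$ and $e^{t\Delta}\PP\dv$ are convolutions with
smooth kernels $P_t$ and $O_t$ which satisfy \cite[Chapter 11]{LR}
\begin{equation}\label{ker}
|\nabla^kP_t(\bar x)|\le C_k(\sqrt t+|\bar x|)^{-3-k},\qquad
|\nabla^kO_t(\bar x)|\le C_k(\sqrt t+|\bar x|)^{-4-k}.
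\end{equation}
On planar fields they act as the corresponding two dimensional operators in the
horizontal components, and without projection in the vertical one. Put
$$
B^+(F)(t,\bar x)=\int_0^t\!\!\int_{\R^3}
(\sqrt{t-s}+|\bar x-\bar y|)^{-4}|F(s,\bar y)|\,d\bar y\,ds,
$$
so that $|B(f,g)|\le CB^+(f\otimes g)$. The integral of
$(\sqrt t+|\bar x|)^{-4}$ over $z$ is at most $C(\sqrt t+|x|)^{-3}$. Hence
Young's inequality in $\R^2$ gives
\begin{equation}\label{young}
\|B^+(F)(t)\|_p\le C\int_0^t(t-s)^{-\frac12-\frac1q+\frac1p}\|F(s)\|_q\,ds,
\qquad1\le q\le p\le\infty.
\end{equation}

{\it {\bf Lemma 3.} Let $0<T\le\infty$.

(i) We have $\|f\|_X\le C[f]$ and $[B^+(f\otimes g)]_T\le C[f]_TN_T(g)$.

(ii) If $[f_n]_T$ and $N_T(g_n)$ are bounded, then $B(f_n,g_n)$ and
$B(g_n,f_n)$ are locally bounded and equicontinuous for $0<t\le T$,
$\bar x\in\R^3$. If also $f_n\to f$ and $g_n\to g$ almost everywhere, they
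converge locally uniformly to $B(f,g)$ and $B(g,f)$.

(iii) If $w_0$ satisfies (\ref{data}), then the function
$$
H(t,\bar x)=\int_{\R^3}(\sqrt t+|\bar x-\bar y|)^{-3}|w_0(\bar y)|\,d\bar y
$$
satisfies $[H]\le CM$. In particular $[e^{t\Delta}w_0]\le CM$.}

\smallskip

{\bf Proof.} (i) The integral of $|f(t)|^2$ over a ball of radius $R$ is at most
$CR^2\|f(t)\|_4^2\le CR^2t^{-1/2}[f]^2$, which gives the first bound. For the
second, note that $\|(f\otimes g)(s)\|_4\le s^{-3/4}[f]_TN_T(g)$, and use
(\ref{young}) with $q=4$ and $p=4,\infty$.

(ii) Let $t\ge2\sigma>0$. By the same computation with $p=\infty$, the intervals
$(0,\sigma)$ and $(t-\sigma,t)$ contribute at most $C\sigma^{1/4}t^{-3/4}$ to
the integral defining $B$, uniformly in $n$. By (\ref{ker}) and
$\partial_tO_t=\Delta O_t$, the integral over $(\sigma,t-\sigma)$ is locally
Lipschitz in $(t,\bar x)$, uniformly in $n$. If $f_n\to f$ and $g_n\to g$, it
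converges by dominated convergence. Letting $\sigma\to0$ we get both claims.

(iii) By scaling it suffices to take $t=1$. Integration over $z$ gives
$H(1)\le C(1+|x|)^{-2}*|w_0|$, with convolution in $\R^2$. This kernel lies in
$L_q(\R^2)$ for all $1<q\le\infty$. Since $K\in L_1+L_3$, the norm of $w_0$ in
$L_1+L_2+L_3$ is at most $CM$. Young's inequality bounds $H(1)$ in $L_4$ and in
$L_\infty$. \eop

Below, weak convergence of measures is tested on continuous functions vanishing
at infinity.

\smallskip

{\it {\bf Lemma 4.} Let $w_n\in\Xi_M$ have data $K*\mu_n+a_n$ as in
(\ref{data}), and let $[w_n]\le A$. Along a subsequence,
$\mu_n\rightharpoonup\mu$, $a_n\rightharpoonup a$ in $L_2$, and $w_n\to w$
locally uniformly for $t>0$. The limit $w$ belongs to $\Xi_M$, has datum
$K*\mu+a$, and satisfies $[w]\le A$.}

\smallskip

{\bf Proof.} Choose weakly convergent subsequences of $\mu_n$ and $a_n$. The
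functions $W(t)*\mu_n+e^{t\Delta}a_n$ are locally equicontinuous for $t>0$.
They converge pointwise to $W(t)*\mu+e^{t\Delta}a$, because $W(t)$ is continuous
and vanishes at infinity. By Lemma 3(ii) we can extract a locally uniform limit
of $w_n$ and pass to the limit in (\ref{mild}). The bounds follow by lower
semicontinuity. \eop

The next lemma combines Schonbek's Fourier splitting \cite{Sch} with a
comparison of the flow to a vortex with a much wider core. A comparison of this
kind underlies the logarithmic energy estimate of \cite{GMa}.

\smallskip

{\it {\bf Lemma 5.} There is a number $A(M)$ such that every datum (\ref{data})
generates at least one $w\in\Xi_M$ with $[w]\le A(M)$.}

\smallskip

{\bf Proof.} By approximation and Lemma 4 we may assume that $\mu$ and $a$ are
smooth and compactly supported. Then there is a global classical solution. Its
horizontal part solves the two dimensional equations, with
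$w^h-K*\mu\in C^1([0,\infty);H^k(\R^2))$ for all $k$ \cite[Chapter 3]{MB}, and
$w^z$ is transported and diffused by $w^h$. In this proof $c$ denotes constants
depending only on $M$.

Let $R>M+2$ be a large number, to be chosen in terms of $M$. Put
$$
V(t)=e^{R^2t\Delta}K*\mu,\qquad g=w^h-V,\qquad g(0)=a^h.
$$
Since $|\widehat V(t,\xi)|\le c|\xi|^{-1}e^{-R^2t|\xi|^2}$, we have
\begin{equation}\label{V}
\begin{gathered}
\|V\|_4\le c(R^2t)^{-1/4},\qquad\|V\|_\infty+\|\nabla V\|_2\le c(R^2t)^{-1/2},\\
\|\nabla V\|_\infty+\|\Delta V\|_2\le c(R^2t)^{-1}.
\end{gathered}
\end{equation}
The energy identity for $g$ is
\begin{equation}\label{en}
\frac12\frac d{dt}\|g\|_2^2+\|\nabla g\|_2^2
=-\int(g\cdot\nabla V+V\cdot\nabla V)\cdot g\,dx-(R^2-1)\int\Delta V\cdot g\,dx.
\end{equation}
We claim that $\|g\|_2<R$ at all times. Suppose not, and let $t>0$ be the first
time at which $\|g(t)\|_2=R$.

We first estimate the low frequencies of $g(t)$. For $0<\rho\le1$ let $\Pi_\rho$
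be the Fourier projection onto $|\xi|\le\kappa:=(\rho/t)^{1/2}$. We have
$$
g(t)=e^{t\Delta}a^h+\big(e^{t\Delta}-e^{R^2t\Delta}\big)K*\mu-B(w^h,w^h)(t).
$$
By Plancherel's theorem the squared $L_2$-norm of the middle term is at most
$$
c\int_0^\infty(e^{-s}-e^{-R^2s})\frac{ds}s=c\log R^2.
$$
For $s\le t$ the tensors $g\otimes g$, $g\otimes V$ and $V\otimes V$ are bounded
in $L_1$, $L_{4/3}$ and $L_2$ by $R^2$, $cR(R^2s)^{-1/4}$ and $c(R^2s)^{-1/2}$,
respectively. Bernstein's inequality gives
$\|\Pi_\rho\dv F\|_2\le C\kappa^{2/q}\|F\|_q$ for $1\le q\le2$. Therefore
$$
\|\Pi_\rho B(w^h,w^h)(t)\|_2\le
c\big(\rho R^2+\rho^{3/4}R^{1/2}+\rho^{1/2}R^{-1}\big)\le c(\rho R^2+1).
$$
Thus, with some $c_1=c_1(M)\ge1$,
\begin{equation}\label{low}
\|\Pi_\rho g(t)\|_2\le c_1\big(\rho R^2+\sqrt{\log R}\,\big),\qquad0<\rho\le1.
\end{equation}

We use (\ref{low}) twice. For $\rho=(4c_1R)^{-1}$ and large $R$ it gives
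$\|\Pi_\rho g(t)\|_2\le R/2$, and so
$$
\|\nabla g(t)\|_2^2\ge\frac\rho t\cdot\frac34R^2=\frac{3R}{16c_1t}.
$$
For $\rho=R^{-3/2}$ it gives $\|\Pi_\rho g(t)\|_2\le c\sqrt R$. For this $\rho$
the bound on $\widehat V$ implies
$R^2\|(I-\Pi_\rho)\Delta V\|_2\le ct^{-1}e^{-\sqrt R/2}$. Together with
(\ref{V}), this bounds the last term of (\ref{en}) by $c\sqrt R/t$. By (\ref{V})
the other integral is at most $c/t$. Hence at time $t$
$$
\frac12\frac d{dt}\|g\|_2^2\le\frac1t\Big(c\sqrt R-\frac{3R}{16c_1}\Big)<0,
$$
if $R=R(M)$ is large enough. This contradicts the choice of $t$ and proves the
claim.

With $R$ fixed, the right-hand side of (\ref{en}) is at most $c/t$ for all $t$.
Hence $\int_{t/2}^t\|\nabla w^h\|_2^2\,ds\le c$. The norm
$\|\nabla w^h\|_2=\|\curl w^h\|_2$ does not increase in time, so
$\|\nabla w^h(t)\|_2+\|\nabla g(t)\|_2\le ct^{-1/2}$. Ladyzhenskaya's inequality
for $g$ and (\ref{V}) give $\|w^h(t)\|_4\le ct^{-1/4}$. For the vertical
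component, the energy identity and the same inequality give
$\int_0^\infty\|w^z\|_4^4\,dt\le c$. As $\|w^z\|_4$ does not increase, we get
$\|w^z(t)\|_4\le ct^{-1/4}$.

Finally we use (\ref{mild}), Lemma 3(iii) and (\ref{young}). The choice
$(q,p)=(2,8)$ gives $\|w(t)\|_8\le ct^{-3/8}$, and then $(q,p)=(4,\infty)$ gives
$\|w(t)\|_\infty\le ct^{-1/2}$. \eop

\section{Reduction to the Oseen vortex}

In this section we estimate the inverse of $I+L_w$, where
$$
L_bu=B(b,u)+B(u,b).
$$
By Lemma 3(i),
\begin{equation}\label{gain}
[L_bu]_T\le C[b]_TN_T(u).
\end{equation}
Note also that if $w_1$ and $w_2$ solve (\ref{mild}) with the same datum, then
\begin{equation}\label{diff}
u+L_bu=0\qquad\mbox{for}\quad u=w_1-w_2,\quad b=\tfrac12(w_1+w_2).
\end{equation}

Let $G(\xi)=(4\pi)^{-1}e^{-|\xi|^2/4}$, and let
$\Omega(t,x)=t^{-1}G(x/\sqrt t)$ be the vorticity of $W$. We need two results
of Gallay and Wayne \cite{GW}. They hold for every $\alpha\in\R$.

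\smallskip

(GW1) {\it Let $\omega\in C((0,T);L_1\cap L_\infty(\R^2))$ solve
$\partial_t\omega+(K*\omega)\cdot\nabla\omega=\Delta\omega$. If $\omega$ is
bounded in $L_1$ and $\omega(t)\rightharpoonup\alpha\delta_0$ as $t\to0$, then
$\omega=\alpha\Omega$.} See also \cite[Theorem 1.1]{GG}.

\smallskip

(GW2) {\it Let $\mathcal H$ be the space of functions of zero mean in
$L_2(\R^2;(1+|\xi|^2)^3d\xi)$. The equation
\begin{equation}\label{ss}
\partial_\tau Z=\Delta Z+\tfrac12\xi\cdot\nabla Z+Z
-\alpha\big((K*G)\cdot\nabla Z+(K*Z)\cdot\nabla G\big)
\end{equation}
generates a semigroup on $\mathcal H$ whose norm at time $\tau$ is at most
$C_\alpha e^{-\tau/2}$.} See also \cite[Proposition 2.4]{GMb}, with $m=3$.

\smallskip

We first transfer these results to velocities which are not assumed to have
localized vorticity.

\smallskip

{\it {\bf Lemma 6.} Let $\alpha\in\R$.

(i) If $w$ is a planar solution with $[w]<\infty$ and datum $\alpha K$, then
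$w=\alpha W$.

(ii) If $u$ is planar, $N_1(u)<\infty$ and $u+L_{\alpha W}u=0$ on $(0,1]$, then
$u=0$ on $(0,1]$.}

\smallskip

{\bf Proof.} In case (i) put $u=w-\alpha W$ and $b=(w+\alpha W)/2$; by scaling
it suffices to show that $u=0$ for $t<1$. In case (ii) put $b=\alpha W$. In both
cases $u=-L_bu$, so $u$ is divergence free. Moreover $[b]<\infty$ and
$\|\nabla^kb(t)\|_\infty\le C_kt^{-(k+1)/2}$.

Suppose that $\|u(t)\|_q\le Ct^{1/q-1/2}$ and that $1/p:=1/q+1/4\le1$. Then
$\|(b\otimes u)(s)\|_p\le Cs^{1/p-1}$, and (\ref{young}) gives
$\|u(t)\|_p\le Ct^{1/p-1/2}$. Starting from $q=\infty$, we reach $p=1$ in four
steps. Now restart the equation at time $t/2$ and apply the singular Gronwall
lemma to the spatial difference quotients of $u$. By induction on $k$ this gives
\begin{equation}\label{loc}
\|\nabla^ku(t)\|_q\le C_kt^{\frac1q-\frac{k+1}2},\qquad1\le q\le\infty,\quad
k\ge0,\quad0<t\le1.
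\end{equation}
By the equation, $u$ is continuous in these norms for $t>0$.

The component $u^z$ solves $\partial_tu^z+d\cdot\nabla u^z=\Delta u^z$, with
$d=w^h$ in case (i) and $d=\alpha W$ in case (ii). So $\|u^z(t)\|_1$ does not
increase. By (\ref{loc}) it tends to zero as $t\to0$, and hence $u^z=0$.

Let $\zeta=\curl u^h$. By (\ref{loc}),
\begin{equation}\label{zeta}
\|\zeta(t)\|_1+t\|\zeta(t)\|_\infty\le C,\qquad\int\zeta\,dx=0.
\end{equation}
Moreover $u=K*\zeta$, since the difference is harmonic and lies in $L_4$.

In case (i), $\zeta(t)$ is bounded in $L_1$ and $\|u(t)\|_1\to0$, so
$\zeta(t)\rightharpoonup0$ as $t\to0$. Thus the vorticity $\alpha\Omega+\zeta$ of
$w$ satisfies the assumptions of (GW1), and $\zeta=0$.

In case (ii) we take the curl of the equation and obtain
$$
\zeta(t)=-\int_0^te^{(t-s)\Delta}\dv F(s)\,ds,\qquad
F=\alpha(W\zeta+u\Omega),\qquad\|F(s)\|_1\le Cs^{-1/2}.
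$$
We claim that $m_k(t):=\||x|^k\zeta(t)\|_1\le C_kt^{k/2}$ for all integers
$k\ge0$. For $k=0$ this is (\ref{zeta}). Assume it for $k-1$. Since
$|x||W|\le C$ and $|u|\le Cs^{-1/2}$, we have
$\||x|^kF(s)\|_1\le Cs^{(k-1)/2}$. Using $|x|^k\le C(|x-y|^k+|y|^k)$ in the
convolution with the gradient of the heat kernel, we find
$$
m_k(t)\le C\int_0^t\Big((t-s)^{\frac{k-1}2}s^{-\frac12}
+(t-s)^{-\frac12}s^{\frac{k-1}2}\Big)ds\le Ct^{k/2}.
$$
This proves the claim.

Put $Z(\tau,\xi)=e^\tau\zeta(e^\tau,e^{\tau/2}\xi)$ for $\tau\le0$. By
(\ref{zeta}) and the moment bounds, $Z$ is bounded and continuous with values in
$\mathcal H$. It is a mild solution of (\ref{ss}), and so it is an orbit of the
semigroup. By (GW2), $\|Z(\tau)\|_{\mathcal H}\le Ce^{-(\tau-\sigma)/2}$ for all
$\sigma<\tau$. Letting $\sigma\to-\infty$ we get $Z=0$, and so $u=0$. \eop

For $\lambda>0$ and $\bar x_0\in\R^3$ define
$$
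f^{\lambda,\bar x_0}(t,\bar x)=\lambda f(\lambda^2t,\bar x_0+\lambda\bar x).
$$
This rescaling commutes with $B$. It preserves $N$, $[\,\cdot\,]$ and the class
$\Xi_M$. In the datum (\ref{data}) it replaces $\mu$ by its image under
$y\mapsto(y-x_0)/\lambda$, and $a$ by $\lambda a(x_0+\lambda\,\cdot)$.

\smallskip

{\it {\bf Lemma 7.} Let $w\in\Xi_M$, $\lambda_n\to0$ and $\bar x_n\in\R^3$.
Along a subsequence, $w^{\lambda_n,\bar x_n}$ converges locally uniformly for
$t>0$ to $\beta W(t,x-x_*)$, for some $\beta\in\R$ and $x_*\in\R^2$. The limit is
determined by the datum of $w$ and the subsequence.}

\smallskip

{\bf Proof.} Let $\mu_n$, $a_n$ be the rescaled data. The integral of $|a_n|^2$
over $|x|<R$ equals that of $|a|^2$ over a disc of radius $\lambda_nR$. Hence
$a_n\rightharpoonup0$. If $|x_n|\to\infty$ along a subsequence, then
$\mu_n\rightharpoonup0$ along it. Otherwise we may assume that $x_n\to y$. For
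every $R$, the $|\mu|$-measure of the set
$\{|x-x_n|<\lambda_nR\}\setminus\{y\}$ then tends to zero. Therefore
$$
\mu_n-\mu(\{y\})\,\delta_{(y-x_n)/\lambda_n}\rightharpoonup0.
$$
In all cases a subsequence of $\mu_n$ converges to some $\beta\delta_{x_*}$,
possibly with $\beta=0$. Lemma 4 and Lemma 6(i) finish the proof. \eop

Now we admit perturbations which depend on $z$.

\smallskip

{\it {\bf Lemma 8.} Let $w_1,w_2\in\Xi_M$ have the same datum, and let
$b=\theta(w_1+w_2)/2$ with $0\le\theta\le1$. If $T<\infty$, $N_T(u)<\infty$ and
$u+L_bu=0$ on $(0,T]\times\R^3$, then $u=0$ there.}

\smallskip

{\bf Proof.} By Lemma 3(ii), $u$ is continuous. Since $b$ is planar, $L_b$
commutes with convolutions in $z$. Convolve $u$ in $z$ with an approximate
identity made of Schwartz functions with compactly supported Fourier transforms.
The resulting fields satisfy the same assumptions and converge to $u$ pointwise.
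By Bernstein's inequality we may therefore assume that, for some $\kappa$,
\begin{equation}\label{band}
\|\partial_zu(t)\|_\infty\le\kappa\|u(t)\|_\infty,\qquad0<t\le T.
\end{equation}

Suppose that $N_t(u)>0$ for every $t>0$. For large $n$ choose $t_n\le1/n$ and
$\bar x_n$ with
$$
t_n^{1/2}|u(t_n,\bar x_n)|\ge\tfrac12N_{1/n}(u)\ge\tfrac12N_{t_n}(u).
$$
Put $\lambda_n=t_n^{1/2}$, $u_n=u^{\lambda_n,\bar x_n}/N_{t_n}(u)$ and
$b_n=b^{\lambda_n,\bar x_n}$. On the time interval $(0,1]$ we have
$$
u_n=-L_{b_n}u_n,\qquad N_1(u_n)=1,\qquad|u_n(1,0)|\ge\tfrac12,\qquad
N_1(\partial_zu_n)\le\kappa\lambda_n,
$$
where the last bound comes from (\ref{band}). By Lemma 7, a subsequence of $b_n$
converges to a translate $b_*$ of a multiple of $W$. By Lemma 3(ii), a further
subsequence of $u_n$ converges locally uniformly to a field $u_*$ with
$u_*+L_{b_*}u_*=0$. We have $N_1(u_*)\le1$ and $|u_*(1,0)|\ge1/2$. Since
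$\kappa\lambda_n\to0$, the field $u_*$ is planar. This contradicts Lemma 6(ii).

Hence $u=0$ on some interval $(0,t_0]$. For $t_0<t\le T$ estimate (\ref{young})
gives
$$
\|u(t)\|_\infty\le Ct_0^{-1/2}\int_{t_0}^t(t-s)^{-1/2}\|u(s)\|_\infty\,ds,
$$
and $u=0$ by the singular Gronwall lemma. \eop

Lemma 8 with $\theta=1$ and (\ref{diff}) show that an element of $\Xi_M$ is
determined by its datum. Together with Lemma 5, this proves the first sentence
of Theorem 1 and the bound
\begin{equation}\label{unif}
[w]\le A(M)\qquad\mbox{for all }w\in\Xi_M.
\end{equation}
We can now prove the main estimate.

\smallskip

{\it {\bf Lemma 9.} There is a constant $C_M$ such that for all $w\in\Xi_M$,
$0\le\theta\le1$ and $u\in X$
\begin{equation}\label{apr}
\|u\|_X\le C_M\|u+\theta L_wu\|_X.
\end{equation}
The operator $I+L_w$ is invertible on $X$, and on every closed subspace of $X$
invariant under $L_w$, with inverse of norm at most $C_M$.}

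\smallskip

{\bf Proof.} We first show that
\begin{equation}\label{aprN}
N(u)\le C_MN(u+\theta L_wu).
\end{equation}
If this fails, there are $w_n\in\Xi_M$, $\theta_n\in[0,1]$ and $u_n$ with
$N(u_n)=1$ such that $f_n=u_n+\theta_nL_{w_n}u_n$ satisfies $N(f_n)\to0$. The
fields
$$
g_n=u_n-f_n=-\theta_nL_{w_n}u_n
$$
are continuous, and $N(g_n)\to1$. After rescaling, which preserves $\Xi_M$ and
$N$, we may assume that $|g_n(1,0)|\ge1/2$.

By (\ref{unif}), Lemma 4 and Lemma 3(ii) we can pass to a subsequence along
which $\theta_n\to\theta$, $w_n\to w\in\Xi_M$ and $g_n\to g$ locally uniformly.
Then $u_n\to g$ almost everywhere. Using Lemma 3(ii) again, we get
$g+\theta L_wg=0$, with $N(g)\le1$ and $g(1,0)\ne0$. This contradicts Lemma 8
with $w_1=w_2=w$. So (\ref{aprN}) holds.

Now let $f=u+\theta L_wu$. By Lemma 3(i), (\ref{gain}), (\ref{unif}) and
(\ref{aprN}),
$$
\|u\|_X\le\|f\|_X+C[L_wu]\le\|f\|_X+CA(M)N(u)\le C_M\|f\|_X,
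$$
which is (\ref{apr}). The operator $L_w$ is bounded on $X$, the estimate is
uniform in $\theta$, and for $\theta=0$ we have the identity. The method of
continuity gives the remaining assertions. \eop

\section{The existence}

It remains to prove parts (i) and (ii) of Theorem 1. Let
$\eta=\|\nabla\Phi-I\|_{L_\infty}\le1/2$. Composition with $\Phi$ or with
$\Phi^{-1}$ is bounded on $X$ by an absolute constant. So by (\ref{KT}) the form
$$
B_\Phi(f,g)=B(f\circ\Phi^{-1},g\circ\Phi^{-1})\circ\Phi
$$
is bounded on $X$, uniformly in $\Phi$. By a change of variables, $B_\Phi$ is
obtained from $B$ by replacing the kernel $O_\tau(\bar x-\bar y)$ with
$O_\tau(\Phi(\bar x)-\Phi(\bar y))J(\bar y)$, where $J=\det\nabla\Phi$. We have
$$
|J-1|\le C\eta,\qquad
|\Phi(\bar x)-\Phi(\bar y)-(\bar x-\bar y)|\le\eta|\bar x-\bar y|.
$$
In particular, the segment joining $\bar x-\bar y$ to
$\Phi(\bar x)-\Phi(\bar y)$ stays at distance at least $|\bar x-\bar y|/2$ from
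the origin. The mean value theorem and (\ref{ker}) give
$$
\big|O_\tau(\Phi(\bar x)-\Phi(\bar y))J(\bar y)-O_\tau(\bar x-\bar y)\big|
\le C\eta(\sqrt\tau+|\bar x-\bar y|)^{-4}.
$$
Thus $E=B_\Phi-B$ satisfies $|E(f,g)|\le C\eta B^+(f\otimes g)$. By Lemma 3(i)
and (\ref{unif}),
\begin{equation}\label{E}
\|E(w,g)\|_X+\|E(g,w)\|_X\le C\eta A(M)\|g\|_X.
\end{equation}

The initial datum is handled in the same way. By (\ref{push}),
$$
(e^{t\Delta}\Phi_\#w_0)(\Phi(\bar x))=\int_{\R^3}
P_t(\Phi(\bar x)-\Phi(\bar y))\,(\nabla\Phi(\bar y))^{-T}w_0(\bar y)\,
J(\bar y)\,d\bar y,
$$
while $e^{t\Delta}w_0=P_t*w_0$. By (\ref{ker}) the difference of these two
fields is at most $C\eta H$, with $H$ as in Lemma 3(iii). Hence
\begin{equation}\label{init}
\big\|(e^{t\Delta}\Phi_\#w_0)\circ\Phi-e^{t\Delta}w_0\big\|_X\le CM\eta.
\end{equation}

We look for the solution in the form $v\circ\Phi=w+u$. Equation (\ref{mild}) for
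$v$ is equivalent to
\begin{equation}\label{fix}
u+L_wu=f-E(w,u)-E(u,w)-B_\Phi(u,u),
\end{equation}
where
$$
f=(e^{t\Delta}v_0)\circ\Phi-e^{t\Delta}w_0-E(w,w).
$$
By (\ref{KT}), (\ref{E}) and (\ref{init}) we have $\|f\|_X\le C_M\delta$. Let
$\mathcal Tu$ be the result of applying $(I+L_w)^{-1}$ to the right-hand side of
(\ref{fix}). By Lemma 9 there is $C_1=C_1(M)\ge1$ such that
$$
\|\mathcal T0\|_X\le C_1\delta,\qquad
\|\mathcal Tu-\mathcal Tu'\|_X\le C_1\big(\delta+\|u\|_X+\|u'\|_X\big)\|u-u'\|_X.
$$
Take $r=1/(8C_1)$ and $\varepsilon=r/(2C_1)$. If $\delta\le\varepsilon$, then
$\|\mathcal T0\|_X\le r/2$, and $\mathcal T$ has Lipschitz constant at most $1/2$
on the closed ball of radius $r$. So $\mathcal T$ has exactly one fixed point $u$
in this ball, and $\|u\|_X\le2C_1\delta\le r$. The field
$v=(w+u)\circ\Phi^{-1}$ solves (\ref{mild}) and satisfies $N(v)<\infty$, so it is
smooth for $t>0$. This proves (i).

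\smallskip

We turn to (ii). Now $E=0$ and $f=e^{t\Delta}u_0$. Let $X_0$ be the closure in
$X$ of the fields which vanish outside a compact subset of
$(0,\infty)\times\R^3$. For $g\in X_0$ we have $t^{1/2}\|g(t)\|_\infty\to0$ as
$t\to\infty$. Every field with
\begin{equation}\label{dec}
|g(t,\bar x)|\le C(1+\sqrt t+|\bar x|)^{-3}
\end{equation}
belongs to $X_0$. Indeed, its truncations to the sets
$\{1/n\le t\le n,\ |\bar x|\le n\}$ converge to it in the norm $[\,\cdot\,]$.

Bound (\ref{dec}) holds for the heat flow of a Schwartz function. By
(\ref{ker}) it also holds for $B(g_1,g_2)$ if $g_1,g_2\in X$ and one of them has
compact support in $(0,\infty)\times\R^3$. By (\ref{KT}) and density, it follows
that $f\in X_0$ and that $B$ maps $X\times X_0$ and $X_0\times X$ into $X_0$. By
Lemma 9, the map $\mathcal T$ preserves $X_0$. Therefore $u\in X_0$ and
$$
\lim_{t\to\infty}t^{1/2}\|v(t)-w(t)\|_\infty=0.
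$$

Finally we compare $w$ with $\alpha W$. Take any $\lambda_n\to\infty$ and
$\bar x_n\in\R^3$, and let $\mu_n$, $a_n$ be the data of
$w^{\lambda_n,\bar x_n}$. If $a\in L_1\cap L_2$, then
$\|a_n\|_1=\lambda_n^{-1}\|a\|_1\to0$. By density, $a_n\rightharpoonup0$ for
every $a\in L_2$. For a continuous $\varphi$ vanishing at infinity, uniform
continuity and dominated convergence give
$$
\int\Big(\varphi\Big(\frac{y-x_n}{\lambda_n}\Big)
-\varphi\Big(-\frac{x_n}{\lambda_n}\Big)\Big)d\mu(y)\to0.
$$
So $\mu_n-\alpha\delta_{-x_n/\lambda_n}\rightharpoonup0$. By Lemma 4 and
Lemma 6(i), the rescalings of $w$ and of $\alpha W$ have the same limit along a
subsequence. Evaluating them at $(t,\bar x)=(1,0)$, we obtain
$$
\lambda_n\big|(w-\alpha W)(\lambda_n^2,\bar x_n)\big|\to0
$$
along this subsequence. Since the sequences were arbitrary,
$t^{1/2}\|w(t)-\alpha W(t)\|_\infty\to0$. This gives (\ref{asym}) and completes
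the proof of Theorem 1. \eop

\end{document}
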